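\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\inv{^{-1}}
\newcommand\PN{\mathrm{N}}
\newcommand\PNN{\mathrm{N}^\sharp}
\newcommand\TT{\mathcal{T}}
\newcommand\rH{\widetilde{H}}
\let\le=\leqslant
\let\ge=\geqslant

\begin{document}

\title{The link condition for Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, when no defining relation has length~$4$, the link condition characterizes the homological Bieri--Neumann--Strebel--Renz invariants of Artin--Tits groups of type~FC and of even Artin--Tits groups. For the other types, using the $K(\pi,1)$ property, we obtain the same result modulo~$2$, and over~$\ZZ$ when no relation has length~$6$ either. The $\Sigma^1$-conjecture follows for all Artin--Tits groups with no relation of length~$4$. By contrast, we disprove the homotopical $\Sigma^2$-conjecture, using a group defined by commutations and one relation of length~$6$.
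\end{abstract}

\maketitle

An Artin--Tits group~$A$ is given by a finite set of generators~$S$ and, for some pairs $\{s,t\}$, a relation
\begin{equation}
\tag{1}
sts\cdots = tst\cdots
\end{equation}
with $m_{st}$ letters on each side; the integer~$m_{st}$ is the \emph{label} of the pair. The Bieri--Neumann--Strebel--Renz invariants $\Sigma^n(A;\ZZ)$ and~$\Sigma^n(A)$ are sets of real characters of~$A$. They determine which subgroups containing $[A,A]$ are of type~$\mathrm{FP}_n$, respectively~$\mathrm{F}_n$ \cite{BNS, BiR, Ren}. For right-angled groups they were computed by Meier, Meinert, and VanWyk~\cite{MMV}, extending the theorem of Bestvina and Brady~\cite{BeB}: a character belongs to the invariant if and only if finitely many links are sufficiently acyclic, or sufficiently connected.

This \emph{link condition} has been extended to general Artin--Tits groups, and it is sufficient whenever the $K(\pi,1)$ property holds \cite{Mei, BCM, EsM}. The problem is its necessity. This is known as the $\Sigma^1$-conjecture in degree one~\cite{Alm} and as the $\Sigma^2$-conjecture in degree two~\cite{Esc}, and it is raised in all degrees in~\cite{EsM}. The main difficulty comes from \emph{dead edges}, the pairs with an even label larger than~$2$ on which the character takes opposite values. The converses in the literature concern special graphs \cite{AlK, Alm, Koc, Esc}, or characters for which nothing is dead, or groups in which one prime divides half of every even label larger than~$2$~\cite{EsM}; see also~\cite{AEM} for generic characters.

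The aim of this paper is to remove these restrictions when no label is~$4$. We prove that the homological link condition is then necessary, for all characters and in all degrees, if $A$ is of type~FC, if $A$ is even, if no label is~$6$, or if the coefficients have characteristic~$2$. The last two cases use the $K(\pi,1)$ property beyond degree one, and one case stays open, namely odd torsion in the presence of the label~$6$. We also prove that the homotopical link condition is \emph{not} necessary, so that the homotopical $\Sigma^2$-conjecture is false.

We reduce the homological question to showing that a certain left ideal of the group algebra does not contain~$1$. This is a linear analogue of the problem studied by Dehornoy and Godelle~\cite{DeG}, who ask for derivations in which nothing is inserted only to be cancelled later. In type~FC we follow their method: we strengthen the statement so that it controls all parabolic subgroups at once, and we carry it through amalgamated products using their transversals.

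There are four sections. In Section~\ref{S:Link}, we state the main result and reduce it to an algebraic condition, Property~$\PN$. In Section~\ref{S:FC}, we establish Property~$\PN$ in type~FC. In Section~\ref{S:Alg}, we treat the other cases by means of Clifford and Temperley--Lieb algebras. Section~\ref{S:Homotopy} contains the counter-example to the homotopical conjecture.

%%%%

\section{The link condition}
\label{S:Link}

The main result is stated in Subsection~\ref{SS:Links}. We describe a complex that computes the invariants in Subsection~\ref{SS:Novikov}, introduce Property~$\PN$ in Subsection~\ref{SS:PropN}, and give applications in Subsection~\ref{SS:Appl}.

\subsection{Dead sets and links}
\label{SS:Links}

We put $m_{st} = \infty$ when there is no relation, and call a pair with a finite label an \emph{edge}. Let $W$ be the Coxeter group associated with~$A$. For $T \subseteq S$, we denote by $A_T$ and~$W_T$ the subgroups generated by~$T$. By~\cite{VdL}, $A_T$ is the Artin--Tits group on~$T$, and we have $A_T \cap A_{T'} = A_{T \cap T'}$. The set~$T$ is \emph{spherical} if $W_T$ is finite, and its \emph{components} are those of its Coxeter diagram. By the classification of finite Coxeter groups, an edge with label at least~$6$ is a component of every spherical set that includes it. The group~$A$ is \emph{of type~FC} if every subset of~$S$ with no label~$\infty$ is spherical, and \emph{even} if no label is odd.

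Throughout, $R$ is $\ZZ$ or a field, and $\chi$ is a \emph{character}, that is, a nonzero homomorphism from~$A$ to~$\mathbb{R}$. It takes the same value at both ends of an edge with an odd label. We call $\chi(g)$ the \emph{height} of~$g$. The Novikov ring~$\Lambda$ consists of the formal $R$-linear combinations of elements of~$A$ that have finitely many terms below any given height. We use the homological invariants through Sikorav's criterion \cite{Sik}, \cite[Theorem~5.3]{Fis}: for $A$ of type~$\mathrm{FP}_n$,
\begin{equation}
\label{E:Sikorav}
\chi \in \Sigma^n(A;R) \quad \Leftrightarrow \quad \mathrm{Tor}_i^{RA}(\Lambda, R) = 0 \text{ for } i \le n.
\end{equation}
Some conventions replace $\chi$ with~$-\chi$ here, which affects nothing below. We recall the relations $\Sigma^1(A;R) = \Sigma^1(A)$ and $\Sigma^n(A;\ZZ) \subseteq \Sigma^n(A;R)$.

\begin{defi}
An element~$s$ of~$S$ is a \emph{dead vertex} if $\chi(s) = 0$ holds, and a \emph{living vertex} otherwise. An edge $\{s,t\}$ is \emph{dead} if its label is even, at least~$4$, and we have $\chi(s) = -\chi(t) \neq 0$. For $T$ spherical, $d(T)$ is the set consisting of the dead vertices of~$T$ and the ends of the dead edges included in~$T$. A \emph{dead set} is a spherical set~$\sigma$, possibly empty, satisfying $d(\sigma) = \sigma$. Its \emph{link} is the simplicial complex
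$$L_\sigma = \{\tau \subseteq S \setminus \sigma \mid \sigma \cup \tau \text{ is spherical and } d(\sigma \cup \tau) = \sigma\}.$$
We say that $\chi$ satisfies the \emph{$n$-link condition over~$R$} if $\rH_j(L_\sigma;R) = 0$ holds for every dead set~$\sigma$ and every $j \le n - 1 - |\sigma|$.
\end{defi}

As usual, $\rH_{-1}(L_\sigma;R)$ vanishes exactly when $L_\sigma$ has a vertex. So the $1$-link condition says that the living complex~$L_\emptyset$ is connected and that every dead vertex is adjacent to a living one. The homotopical link condition is obtained by requiring that $L_\sigma$ be $(n-1-|\sigma|)$-connected.

We allow the label~$4$ under a restriction on the character.

\begin{defi}
A character~$\chi$ is \emph{regular} if, for every subset of~$S$ of type~$B_r$, $r \ge 2$, on which $\chi$ is not identically zero, we have $a + (r-1)b \neq 0$. Here $b$ is the value of~$\chi$ on the $r-1$ generators that form the subdiagram of type~$A_{r-1}$, and $a$ is its value on the remaining generator.
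\end{defi}

If no label is~$4$, every character is regular. For a regular character, all dead edges have label at least~$6$, and the above condition is the form taken by the strong $n$-link condition of~\cite{BCM, EsM}. Our main result is as follows.

\begin{prop}
\label{P:Main}
Let $\chi$ be a regular character of an Artin--Tits group~$A$. Assume that $A$ has the $K(\pi,1)$ property or that $n$ is~$1$, and that at least one of the following holds:

{\rm(i)} The group~$A$ is of type~FC;

{\rm(ii)} The group~$A$ is even;

{\rm(iii)} No dead edge has label~$6$;

{\rm(iv)} The ring~$R$ is a field of characteristic~$2$.

\noindent Then $\chi$ lies in $\Sigma^n(A;R)$ if and only if it satisfies the $n$-link condition over~$R$.
\end{prop}

The $K(\pi,1)$ property means that the Salvetti complex of~$A$ is aspherical. It holds in type~FC~\cite{ChD} and for even groups, which are locally reducible~\cite{Cha}. A proof for all Artin--Tits groups is given in the recent preprint~\cite{OAI}; we keep the property as a hypothesis, so that our proofs do not depend on that work.

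\subsection{The Novikov complex}
\label{SS:Novikov}

For $w$ in~$W$, let $\widetilde w$ be the element of~$A$ represented by any reduced expression of~$w$. For $\sigma \subseteq T$ with $T$ spherical, put
$$\theta_{T,\sigma} = \sum (-1)^{\ell(w)}\, \widetilde w,$$
where $w$ ranges over the elements of~$W_T$ that have minimal length in~$wW_\sigma$. Additivity of lengths gives
\begin{equation}
\label{E:Trans}
\theta_{T,\sigma} = \theta_{T,\rho}\, \theta_{\rho,\sigma} \quad \text{for } \sigma \subseteq \rho \subseteq T.
\end{equation}
The chain complex~$C$ of the universal cover of the Salvetti complex is the free left $RA$-module with one generator~$e_T$ of degree~$|T|$ for each spherical set~$T$, and
$$\partial e_T = \sum_{s \in T} \pm\, \theta_{T, T \setminus s}\, e_{T \setminus s},$$
with the usual simplicial signs \cite{Sal, DaL}. Put $\widehat C = \Lambda \otimes_{RA} C$. Under the $K(\pi,1)$ property, $H_i(\widehat C)$ is the group $\mathrm{Tor}_i^{RA}(\Lambda,R)$ of~\eqref{E:Sikorav}. For $i \le 1$, this holds unconditionally, since the universal cover is simply connected.

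Until the end of Subsection~\ref{SS:PropN}, we assume that $\chi$ is regular.

\begin{lemm}
\label{L:Unit}
For every spherical set~$T$, the element~$\theta_{T,d(T)}$ is invertible in~$\Lambda$.
\end{lemm}

\begin{proof}
It is enough to show that $\theta_{T,d(T)}$ has only one term of minimal height. Put $P_T = \sum_{w \in W_T} X^{\chi(\widetilde w)}$. The heights of the terms of~$\theta_{T,d(T)}$ are counted by $P_T/P_{d(T)}$, so we must show that the lowest coefficient of this quotient is~$1$. The quotient is multiplicative over components, and we may assume that $T$ is irreducible. For $d(T) = T$, there is nothing to prove. If $\chi$ is constant and nonzero on~$T$, the only lowest term comes from~$1$ or from the longest element.

In the remaining cases, $T$ is of type $I_2(2k)$, $B_r$, or~$F_4$, it is not a dead edge, and $\chi$ takes two distinct values~$a, b$ on it. Write $[i]_c$ for $1 + X^c + \cdots + X^{(i-1)c}$. By~\cite{Mac}, $P_T$ is respectively
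\begin{gather*}
[2]_a [2]_b [k]_{a+b}, \qquad\qquad \prod_{j=0}^{r-1} [2]_{a+jb}\, [j+1]_b,\\
[2]_a [3]_a [2]_b [3]_b [2]_{a+b} [2]_{2a+b} [2]_{a+2b} [2]_{2a+2b} [2]_{3a+3b}.
\end{gather*}
The lowest coefficient of~$[i]_c$ is~$1$ for $c \neq 0$. As $\chi$ is regular and $T$ is not a dead edge, the subscripts that involve both $a$ and~$b$ are nonzero. If $a$ or~$b$ is zero, the product of the factors with that subscript is exactly~$P_{d(T)}$. The result follows.
\end{proof}

For $s$ in~$T$, the set $d(T \setminus s)$ equals~$d(T)$ if $s$ is not in~$d(T)$, and it is a proper subset of~$d(T)$ otherwise. Hence the generators~$e_T$ with $|d(T)| \le r$ span a subcomplex~$F_r$ of~$\widehat C$; we put $F_{-1} = 0$. A filtration of this kind is used in~\cite{EsM}, to which the sufficiency of the link condition is due.

\begin{lemm}
\label{L:Filtration}
{\rm(i)} For suitable signs, the elements $e'_T = \pm\,\theta_{T,d(T)}\inv e_T$ form a basis of~$\widehat C$ such that the map $e'_{\sigma \cup \tau} \mapsto \tau$ identifies $F_r/F_{r-1}$ with the direct sum, over the dead sets~$\sigma$ of cardinality~$r$, of the augmented chain complexes of the links~$L_\sigma$ with coefficients in~$\Lambda$, degrees being raised by~$r+1$.

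{\rm(ii)} If $\chi$ satisfies the $n$-link condition over~$R$, we have $H_i(F_r) = 0$ for all~$r$ and all $i \le n$.
\end{lemm}

\begin{proof}
(i) Let $\sigma = d(T)$ and $s \in T \setminus \sigma$. By~\eqref{E:Trans} and Lemma~\ref{L:Unit}, we have $\theta_{T,\sigma}\inv \theta_{T,T \setminus s} = \theta_{T \setminus s, \sigma}\inv$. So $\partial e'_T$ is congruent to $\sum_{s \in T \setminus \sigma} \pm e'_{T \setminus s}$ modulo~$F_{|\sigma|-1}$. The signs become those of~$L_\sigma$ if the sign in~$e'_T$ is that of the shuffle that puts $T \setminus \sigma$ before~$\sigma$.

(ii) By~(i) and the universal coefficient theorem, $H_i(F_r/F_{r-1})$ is zero for $i \le n$. Use induction on~$r$.
\end{proof}

\subsection{Property~$\PN$}
\label{SS:PropN}

For the converse, we must show that the homology of a link survives in~$\widehat C$. For an edge~$\{u,v\}$ with label~$2k$, put
$$p_{uv} = 1 + uv + \cdots + (uv)^{k-1}.$$
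Expanding the right-hand side gives
\begin{equation}
\label{E:Dihedral}
\theta_{\{u,v\},\emptyset} = (u-1)(v\, p_{uv} - p_{vu}).
\end{equation}
So a dead edge contributes nothing on a vector that is annihilated by $p_{uv}$ and~$p_{vu}$.

\begin{defi}
Let $K$ be a field and $E$ be a set of edges with even labels. We denote by~$J$ the \emph{left} ideal of~$KA$ generated by the elements $p_{uv}$ and~$p_{vu}$ for $\{u,v\}$ in~$E$. We say that $(A,E)$ satisfies \emph{Property~$\PN$} (for ``no collapse'') over~$K$ if $1$ does not belong to~$J$.
\end{defi}

Equivalently, some $KA$-module contains a nonzero vector annihilated by all these elements. Let $D$ be the set of dead vertices, and $E_\chi$ the set of dead edges.

\begin{prop}
\label{P:Reduction}
Assume that $(A_{S \setminus D}, E_\chi)$ satisfies Property~$\PN$ over every field that is a quotient of~$R$. Then $H_i(\widehat C)$ vanishes for all $i \le n$ if and only if $\chi$ satisfies the $n$-link condition over~$R$.
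\end{prop}

We first construct suitable coefficients. The treatment of dead vertices is inspired by Solomon's decomposition of the algebra of a Coxeter group~\cite{Sol}.

\begin{lemm}
\label{L:Vector}
Assume that $K$ is a field quotient of~$R$ over which $(A_{S \setminus D}, E_\chi)$ satisfies Property~$\PN$, and let $\sigma$ be a dead set. Then there exist a $K$-vector space~$M$ that is a left $\Lambda$-module and a nonzero vector~$\xi$ of~$M$ such that $\theta_{T,\sigma}\, \xi = 0$ holds for every spherical set~$T$ satisfying $T \supseteq \sigma$ and $d(T) \neq \sigma$.
\end{lemm}

\begin{proof}
No edge with an odd label joins $D$ to~$S \setminus D$. So there is a homomorphism $A \to W_D$ that erases the living vertices, and a homomorphism $A \to A_{S \setminus D}$ that erases the dead ones. Put $\sigma_0 = \sigma \cap D$, and write $\pi_\rho$ for $\sum_{w \in W_\rho} (-1)^{\ell(w)} w$.

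Let $N_1$ be the quotient of~$KW_D$ by the left ideal generated by the elements~$\pi_{\sigma_0 \cup t}$ with $t \in D \setminus \sigma_0$ and $\sigma_0 \cup t$ spherical. Let $\xi_1$ be the class of~$\pi_{\sigma_0}$. By~\eqref{E:Trans}, each $\theta_{\sigma_0 \cup t, \sigma_0}$ annihilates~$\xi_1$. To see that $\xi_1$ is nonzero, consider the linear form~$f$ on~$KW_D$ that adds up the coefficients of the elements of~$W_{D \setminus \sigma_0}$. We have $f(\pi_{\sigma_0}) = 1$. A coset $gW_{\sigma_0 \cup t}$ meets~$W_{D \setminus \sigma_0}$ either nowhere or in a pair $\{h, ht\}$, whose elements occur with opposite signs in~$g\pi_{\sigma_0 \cup t}$. Hence $f$ vanishes on the ideal.

Let $N_2$ be a $KA_{S \setminus D}$-module with a nonzero vector~$\xi_2$ as provided by Property~$\PN$. Let $A$ act diagonally on $N = N_1 \otimes_K N_2$. Define~$M$ to be the space of the series $\sum_{c \in \mathbb{R}} y_c X^c$, with $y_c$ in~$N$, that have finitely many nonzero terms below any given exponent. The rule $g \cdot yX^c = (gy) X^{c + \chi(g)}$ makes~$M$ into a $\Lambda$-module. Put $\xi = (\xi_1 \otimes \xi_2)X^0$. All terms of~$\theta_{\sigma_0 \cup t,\sigma_0}$ have height zero and act on~$N_1$ only. For $\{u,v\}$ dead, all terms of $p_{uv}$ and~$p_{vu}$ have height zero and act on~$N_2$ only. So these elements annihilate~$\xi$.

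Now let $T$ be as in the statement, and recall that its dead edges are components. If $T \setminus \sigma$ contains a dead vertex~$t$, then $\theta_{T,\sigma}$ is a left multiple of~$\theta_{\sigma \cup t, \sigma}$, which is~$\theta_{\sigma_0 \cup t, \sigma_0}$. Otherwise, $T$ includes a dead edge~$e$ disjoint from~$\sigma$, and $\theta_{T,\sigma}$ is a left multiple of~$\theta_{\sigma \cup e, \sigma}$, which is~$\theta_{e,\emptyset}$. We conclude using~\eqref{E:Dihedral}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Reduction}]
One direction is Lemma~\ref{L:Filtration}(ii). For the other, let $n$ be minimal such that the $n$-link condition fails. We show that $H_n(\widehat C)$ is nonzero. There is a dead set~$\sigma$ with $\rH_j(L_\sigma;R) \neq 0$ for $j = n-1-|\sigma|$. This module is finitely generated, so it maps onto a field~$K$ that is a quotient of~$R$. Hence $L_\sigma$ carries a $j$-cycle $z = \sum z_\tau \tau$ over~$R$ and a $j$-cocycle~$\varphi$ over~$K$ with $\varphi(z) \neq 0$.

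Put $Z = \sum z_\tau e'_{\sigma \cup \tau}$. Then $\partial Z$ is an $(n-1)$-cycle of~$F_{|\sigma|-1}$. By the minimality of~$n$ and Lemma~\ref{L:Filtration}(ii), we have $\partial Z = \partial Z'$ for some~$Z'$ in~$F_{|\sigma|-1}$. So $Z - Z'$ is a cycle.

Take $M$ and~$\xi$ as in Lemma~\ref{L:Vector}. Define a $\Lambda$-linear map $\Phi$ from~$\widehat C_n$ to~$M$ by $\Phi(e'_T) = \varphi(T \setminus \sigma)\, \xi$ for $d(T) = \sigma$, and $\Phi(e'_T) = 0$ otherwise. We claim that $\Phi$ vanishes on boundaries. Let $T$ be spherical of cardinality~$n+1$. For $d(T) = \sigma$, we find $\Phi(\partial e'_T) = \varphi(\partial(T \setminus \sigma))\, \xi = 0$. For $d(T) \neq \sigma$, only the faces $T \setminus s$ with $d(T \setminus s) = \sigma$ contribute to~$\Phi(\partial e_T)$. Each of them contributes a scalar multiple of
$$\theta_{T,T \setminus s}\, \theta_{T \setminus s,\sigma}\, \xi = \theta_{T,\sigma}\, \xi,$$
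which is zero. This proves the claim. As $\Phi(Z-Z') = \varphi(z)\, \xi$ is nonzero, $Z-Z'$ is not a boundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Main}]
Being of type~FC and being even both pass to~$A_{S \setminus D}$. The graph formed by the dead edges is bipartite, according to the sign of~$\chi$, and its labels are at least~$6$. So $(A_{S \setminus D},E_\chi)$ satisfies Property~$\PN$ over the required fields, by Proposition~\ref{P:FC} in case~(i), by Proposition~\ref{P:Even} in case~(ii), and by Proposition~\ref{P:Clifford} in cases (iii) and~(iv). Apply Proposition~\ref{P:Reduction} and~\eqref{E:Sikorav}.
\end{proof}

\subsection{Applications}
\label{SS:Appl}

Assume that no label is~$4$, and that $A$ is of type~FC, or is even, or has the $K(\pi,1)$ property and no label~$6$. Then Proposition~\ref{P:Main} determines $\Sigma^n(A;\ZZ)$ for every~$n$; for $n = 2$, this is the homological part of the conjecture of~\cite{Esc}. By~\cite{BiR}, a subgroup containing~$[A,A]$ is of type~$\mathrm{FP}_n$ if and only if every character that vanishes on it satisfies the $n$-link condition over~$\ZZ$.

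In degree one, no assumption on the type is needed. Call \emph{odd classes} the connected components of the graph on~$S$ formed by the edges with an odd label.

\begin{prop}
\label{P:SigmaOne}
Let $A$ be any Artin--Tits group.

{\rm(i)} A character with no dead edge of label~$4$ lies in~$\Sigma^1(A)$ if and only if it satisfies the $1$-link condition. So the $\Sigma^1$-conjecture holds whenever no label is~$4$.

{\rm(ii)} If no label is~$4$, the subgroup $[A,A]$ is finitely generated if and only if any two odd classes are joined by an edge of label~$2$ and every vertex has a neighbour in each odd class other than its own.
\end{prop}

\begin{proof}
(i) The condition is sufficient by~\cite{Mei}. Conversely, let $A'$ be the quotient of~$A$ obtained by replacing every label~$4$ with~$2$. The character~$\chi$ induces a regular character of~$A'$, with the same dead vertices and dead edges. Membership in~$\Sigma^1$ passes to quotients, so we can apply Proposition~\ref{P:Main}(iv) to~$A'$ with $n = 1$ and $R = \FF_2$.

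(ii) By~\cite{BNS}, $[A,A]$ is finitely generated if and only if all characters lie in~$\Sigma^1(A)$. The stated conditions imply the $1$-link condition for every character. To see that they are necessary, apply~(i) to the characters that take the value~$1$ on one class, $0$ or~$-1$ on a second class, and $0$ elsewhere.
\end{proof}

%%%%

\section{Artin--Tits groups of type~FC}
\label{S:FC}

This section is devoted to the following result.

\begin{prop}
\label{P:FC}
If $A$ is of type~FC and all labels in~$E$ are even and at least~$6$, then $(A,E)$ satisfies Property~$\PN$ over every field.
\end{prop}

We introduce a stronger Property~$\PNN$ in Subsection~\ref{SS:Sharp}, verify it in spherical type in Subsection~\ref{SS:Spherical}, and show in Subsection~\ref{SS:Amalgam} that it passes to amalgamated products. This is the scheme of~\cite[Section~2]{DeG}, which itself builds on Altobelli's work~\cite{Alt}. The field~$K$ and the set~$E$ are fixed.

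\subsection{Property~$\PNN$}
\label{SS:Sharp}

An expression of~$1$ as a combination of elements~$g\,p_{uv}$ would be a derivation in which many group elements are introduced and then cancel. Dehornoy and Godelle prove that, in type~FC, insertions of factors $ss\inv$ or~$s\inv s$ can be eliminated from the derivations of trivial words; in particular, no new letter has to appear. We aim at the linear counterpart: an element of~$J$ written with the letters of~$T$ can be derived using the letters of~$T$ only.

For $T \subseteq S$, let $J_T$ be the left ideal of~$KA_T$ associated with the edges of~$E$ that are included in~$T$, and put $M_T = KA_T/J_T$. We say that a set of group elements is a basis of~$M_T$ if it projects bijectively onto one.

\begin{defi}
We say that $(A,E)$ satisfies \emph{Property~$\PNN$} if there is a subset~$B$ of~$A$ such that $B \cap A_T$ is a basis of~$M_T$ for every $T \subseteq S$.
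\end{defi}

\begin{lemm}
\label{L:Implies}
Property~$\PNN$ implies $J \cap KA_T = J_T$ for every~$T$. In particular, it implies Property~$\PN$.
\end{lemm}

\begin{proof}
The natural map from~$M_T$ to~$M_S$ sends a basis to part of a basis, so it is injective. For the last assertion, take $T = \emptyset$.
\end{proof}

Our main tool is the following consequence of the property called~$\mathrm{H}^\sharp$ in~\cite{DeG}.

\begin{lemm}[{\cite[Definition~2.3 and Proposition~2.5]{DeG}}]
\label{L:Transversal}
Assume that $A$ is of type~FC, and let $S_0 \subseteq S$. Then there is a set~$\TT$ of representatives for the cosets~$gA_{S_0}$, containing~$1$, such that, for every $T \subseteq S$, each element of~$A_T$ is the product of an element of $\TT \cap A_T$ and an element of~$A_{T \cap S_0}$.
\end{lemm}

Thus $\TT \cap A_T$ is a set of representatives for the cosets of~$A_{T \cap S_0}$ in~$A_T$, simultaneously for all~$T$.

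\subsection{The spherical case}
\label{SS:Spherical}

The next lemma is the only point of this section where the bound on the labels is essential.

\begin{lemm}
\label{L:Dihedral}
Let $e = \{u,v\}$ be an edge of~$E$. Then the elements of $\langle u \rangle \cup \langle v \rangle$ are linearly independent in~$M_e$.
\end{lemm}

\begin{proof}
Let $2k$ be the label of~$e$, and put $x = uv$ and $y = vu = u\inv xu$. The element~$x^k$ is central in~$A_e$, and $x^k - 1 = (x-1)p_{uv}$ lies in~$J_e$. So $M_e$ is a quotient of~$KG$, where $G = A_e/\langle x^k \rangle$ is the free product of the infinite cyclic group~$\langle u \rangle$ and the cyclic group~$\langle x \rangle$ of order~$k$. The kernel~$I$ of $KG \to M_e$ is spanned by the sums of the cosets $g\langle x \rangle$ and~$g\langle y \rangle$.

Consider the graph whose vertices are these cosets, each element~$g$ of~$G$ being an edge from $g\langle x \rangle$ to~$g\langle y \rangle$. As $\langle x \rangle$ and~$\langle y \rangle$ generate their free product in~$G$, this graph is a $k$-regular forest. A nonzero element of~$I$ is given by a finitely supported function on the vertices, the coefficient of an edge being the sum of the values at its ends. A connected component of the support with $q$ vertices has $kq - 2(q-1) \ge k$ outgoing edges, and each of them has a nonzero coefficient. Hence every nonzero element of~$I$ involves at least $k \ge 3$ elements of~$G$.

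Now grade~$KG$ by giving degree~$1$ to~$u$ and degree~$-1$ to~$v$. The subspace~$I$ is homogeneous. In degree $i \neq 0$, the set $\langle u \rangle \cup \langle v \rangle$ contains only $u^i$ and~$v^{-i}$, which are distinct in~$G$ as $v\inv$ is~$x\inv u$. In degree zero, it contains only~$1$. So no nontrivial combination of its elements lies in~$I$.
\end{proof}

\begin{lemm}
\label{L:Spherical}
If $S$ is spherical, then $(A,E)$ satisfies Property~$\PNN$.
\end{lemm}

\begin{proof}
Assume first that $S$ is irreducible. If $E$ is empty, take $B = A$. Otherwise $S$ is a single edge $\{u,v\}$ of~$E$. By Lemma~\ref{L:Dihedral}, we can extend $\langle u \rangle \cup \langle v \rangle$ to a basis of~$M_S$ consisting of elements of~$A$, and this basis is suitable. In general, $M_T$ is the tensor product of the spaces~$M_{T \cap S'}$, where $S'$ ranges over the components of~$S$. We take for~$B$ the product of the sets obtained for the components.
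\end{proof}

\subsection{Preservation under amalgamation}
\label{SS:Amalgam}

Assume now that $A$ is of type~FC and that $m_{st} = \infty$ holds for some $s, t$. Put $S_1 = S \setminus s$, $S_2 = S \setminus t$, and $S_0 = S_1 \cap S_2$. For $T \subseteq S$, write $T_i$ for~$T \cap S_i$. Every edge included in~$T$ is included in $T_1$ or~$T_2$. So $A_T$ is the amalgamated product of $A_{T_1}$ and~$A_{T_2}$ over~$A_{T_0}$, and $J_T$ is generated by $J_{T_1}$ and~$J_{T_2}$.

For $i = 1,2$, we assume that a subset~$B_i$ of~$A_{S_i}$ witnesses Property~$\PNN$ for~$A_{S_i}$. We let $\TT_i$ be the transversal of~$A_{S_0}$ in~$A_{S_i}$ given by Lemma~\ref{L:Transversal}.

\begin{defi}
For $T \subseteq S$, let $B(T)$ consist of the elements of $B_1 \cap A_{T_0}$ and of the products
\begin{equation}
\label{E:Normal}
g_1 \cdots g_r\, b, \qquad r \ge 0,
\end{equation}
for which there is an alternating sequence $i_1, \dots, i_r, i$ in~$\{1,2\}$ such that each~$g_j$ is a nontrivial element of $\TT_{i_j} \cap A_T$ and $b$ lies in $(B_i \cap A_T) \setminus A_{S_0}$.
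\end{defi}

\begin{lemm}
\label{L:Basis}
The set~$B(T)$ is a basis of~$M_T$.
\end{lemm}

\begin{proof}
The module~$M_T$ is the pushout of the modules induced to~$A_T$ from $M_{T_1}$ and~$M_{T_2}$ over the module induced from~$M_{T_0}$. Equivalently, it is the colimit of a diagram of vector spaces on the Bass--Serre tree of~$A_T$, with the space $g \otimes M_{T_i}$ at the vertex~$gA_{T_i}$ and the space $g \otimes M_{T_0}$ on the edge~$gA_{T_0}$. By the hypothesis on~$B_i$, the map from $M_{T_0}$ to~$M_{T_i}$ is injective, and $(B_i \cap A_T) \setminus A_{S_0}$ is a basis of a complement of its image.

Each vertex is uniquely written $gA_{T_i}$ with $g = g_1 \cdots g_r$ and~$i$ as in~\eqref{E:Normal}. The edge that leads from it toward the base edge~$A_{T_0}$ is~$gA_{T_0}$. Start from the base edge, whose space has the basis $B_1 \cap A_{T_0}$, and add the vertices one at a time by increasing values of~$r$. Each step is a pushout along the injection of $g \otimes M_{T_0}$ into~$g \otimes M_{T_i}$. So it preserves the space already constructed, and adds a direct summand whose basis consists of the elements~$gb$ of~\eqref{E:Normal}. The result follows by passing to the limit.
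\end{proof}

\begin{lemm}
\label{L:Restrict}
We have $B(S) \cap A_T = B(T)$ for every $T \subseteq S$.
\end{lemm}

\begin{proof}
The inclusion from right to left is clear, and so is the converse for the elements of $B_1 \cap A_{S_0}$. Assume that an element $g = g_1 \cdots g_r b$ of~$B(S)$ lies in~$A_T$. Write $b = g_{r+1}h$ with $g_{r+1}$ in $\TT_i \setminus \{1\}$ and $h$ in~$A_{S_0}$. Then $g_1 \cdots g_{r+1}h$ is the normal form of~$g$ in the amalgamated product~$A$, relative to $\TT_1$ and~$\TT_2$. By Lemma~\ref{L:Transversal}, $g$ also has a normal form in~$A_T$ relative to $\TT_1 \cap A_T$ and $\TT_2 \cap A_T$, and the latter is a normal form in~$A$ as well. By uniqueness, $g_1, \dots, g_{r+1}$, and~$h$ lie in~$A_T$. So $g$ belongs to~$B(T)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:FC}]
We establish Property~$\PNN$ by induction on~$|S|$. If no label is infinite, $S$ is spherical and Lemma~\ref{L:Spherical} applies. Otherwise, the induction hypothesis provides $B_1$ and~$B_2$, and $B(S)$ is suitable by Lemmas \ref{L:Basis} and~\ref{L:Restrict}. Property~$\PN$ then follows from Lemma~\ref{L:Implies}.
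\end{proof}

%%%%

\section{An algebraic approach}
\label{S:Alg}

Outside type~FC, we do not know a basis of~$KA/J$. We construct instead explicit modules in which the generators act as involutions. Clifford algebras are used in Subsection~\ref{SS:Clifford}, and Temperley--Lieb algebras in Subsection~\ref{SS:Even}.

\subsection{Clifford algebras}
\label{SS:Clifford}

\begin{prop}
\label{P:Clifford}
Let $A$ be any Artin--Tits group and $E$ a set of edges with even labels. Then $(A,E)$ satisfies Property~$\PN$ over~$K$ in each of the following cases:

{\rm(i)} All labels in~$E$ are at least~$6$, and $K$ has characteristic~$2$;

{\rm(ii)} All labels in~$E$ are at least~$8$.
\end{prop}

We adapt the classical spin representations of reflection groups~\cite{Mor}. Choose angles $\omega_{st} = \omega_{ts}$ in $(0,\pi) \cap \mathbb{Q}\pi$, and let $O$ be a ring of cyclotomic integers that contains all the numbers $2\cos\omega_{st}$. Let $\mathrm{Cl}(\omega)$ be the $O$-algebra with generators~$\alpha_s$, $s \in S$, and relations
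$$\alpha_s^2 = 1, \qquad \alpha_s\alpha_t + \alpha_t\alpha_s = 2\cos\omega_{st} \quad \text{for } s \neq t.$$
This is the Clifford algebra of a quadratic form on~$O^S$, so it is a free $O$-module of rank~$2^{|S|}$. The element $x = \alpha_s\alpha_t$ satisfies $x + x\inv = 2\cos\omega_{st}$. Hence, over~$\mathbb{C}$, it is diagonalizable with eigenvalues among~$e^{\pm i\omega_{st}}$. By freeness, a polynomial identity with coefficients in~$O$ that holds over~$\mathbb{C}$ holds over~$O$. It then holds over the algebraic closure~$\overline K$, which we make into an $O$-algebra by choosing any ring homomorphism from~$O$ to it.

The generators are involutions, and $\omega_{st} = \pi/2$ makes them anticommute rather than commute. We remove this sign in two ways.

\begin{proof}[Proof of Proposition~\ref{P:Clifford}]
(i) Take $\omega_{st} = 2\pi/m_{st}$ if $m_{st}$ is odd, $\omega_{st} = 2\pi/k$ for an edge of~$E$ with label~$2k$, and $\omega_{st} = \pi/2$ otherwise. Send~$s$ to~$\alpha_s$ in the nonzero algebra $\mathrm{Cl}(\omega) \otimes_O \overline K$. In the first case we have $x^{m_{st}} = 1$, which for involutions is the Artin--Tits relation. In the second case, the eigenvalues of $x$ and~$x\inv$ are nontrivial $k$th roots of unity. So $p_{st}$ and~$p_{ts}$ are mapped to~$0$, and $x^k = 1 = x^{-k}$ gives the relation. In the third case, $m_{st}$ is even or infinite, and $\alpha_s$ and~$\alpha_t$ commute since the characteristic is~$2$. We obtain a unital algebra homomorphism from~$KA$ to a nonzero algebra that vanishes on~$J$.

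(ii) Send~$s$ to the involution $\alpha_s \otimes \alpha'_s$ of the ordinary tensor product $\mathrm{Cl}(\omega) \otimes_O \mathrm{Cl}(\omega')$, where, in the same three cases, $(\omega_{st}, \omega'_{st})$ is respectively
$$(2\pi/m_{st},\, 2\pi/m_{st}), \qquad (3\pi/k,\, \pi/k), \qquad (\pi/2,\, \pi/2).$$
The hypothesis $k \ge 4$ ensures $3\pi/k < \pi$. The image of~$st$ is diagonalizable over~$\mathbb{C}$, with eigenvalues among~$e^{i(\pm\omega_{st} \pm \omega'_{st})}$. In the first case these are $m_{st}$th roots of unity. In the second case they are $e^{\pm 2\pi i/k}$ and~$e^{\pm 4\pi i/k}$, which are nontrivial $k$th roots of unity. In the third case they are~$\pm1$, so the images of $s$ and~$t$ commute. We extend the scalars to~$\overline K$ and conclude as in~(i).
\end{proof}

\subsection{Even groups}
\label{SS:Even}

\begin{prop}
\label{P:Even}
If $A$ is even, the graph $(S,E)$ is bipartite, and all labels in~$E$ are at least~$6$, then $(A,E)$ satisfies Property~$\PN$ over every field.
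\end{prop}

We use Graham's basis theorem \cite[Theorem~6.2]{Gra}, see also~\cite{GrL}, with the Hecke parameter specialized to~$1$. Let $W'$ be a Coxeter group, and let $I$ be the two-sided ideal of~$KW'$ generated by the sums $\sum_{w \in \langle s,t \rangle} w$, where $s,t$ are generators such that $st$ has finite order at least~$3$. The theorem says that the fully commutative elements of~$W'$ form a basis of~$KW'/I$. These are the elements any two reduced expressions of which are connected by commutations; they include all products of distinct, pairwise commuting generators.

\begin{proof}[Proof of Proposition~\ref{P:Even}]
Let $W'$ be the Coxeter group on~$S$ in which an edge of~$E$ with label~$2k$ receives the label~$k$, and all other pairs commute. As $A$ is even, it maps onto~$W'$. Let $U$ be one side of a bipartition of~$(S,E)$. Its elements commute in~$W'$, so, by Graham's theorem, $\xi = \prod_{u \in U}(1+u)$ is nonzero in~$KW'/I$.

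Let $\{u,v\}$ be an edge of~$E$, with $u$ in~$U$. Both $p_{uv}$ and~$p_{vu}$ are mapped to the sum~$p$ of the elements of~$\langle uv \rangle$, and $p\,(1+u)$ is the sum of the elements of~$\langle u,v \rangle$, which lies in~$I$. As $\xi$ is a right multiple of~$1+u$, we obtain $p\,\xi = 0$.
\end{proof}

This completes the proof of Proposition~\ref{P:Main}.

%%%%

\section{The homotopical invariant}
\label{S:Homotopy}

The homotopical $\Sigma^2$-conjecture of~\cite{Esc} predicts in particular that, if no label is~$4$, then $\chi \in \Sigma^2(A)$ forces $L_\emptyset$ to be simply connected. It is left open there even for even groups in which one prime divides half of every label larger than~$2$. We show that it fails within that family, for a group to which Proposition~\ref{P:Main} applies.

\begin{prop}
\label{P:Counter}
There exist an Artin--Tits group~$A$ of type~FC, in which one edge has label~$6$ and all other edges have label~$2$, and a character $\chi: A \to \ZZ$ such that the kernel of~$\chi$ is finitely presented, although $\pi_1(L_\emptyset)$ is the alternating group of degree~$5$. Hence $\chi$ lies in~$\Sigma^2(A)$ and does not satisfy the homotopical $2$-link condition.
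\end{prop}

We prove a group-theoretic lemma in Subsection~\ref{SS:Triples} and construct the example in Subsection~\ref{SS:Example}. Some open cases are discussed in Subsection~\ref{SS:Further}.

\subsection{Triples of homomorphisms}
\label{SS:Triples}

An edge of label~$6$ imposes relations with three terms. By the previous sections, such relations do not kill the homology of~$L_\emptyset$ in our setting, but they can kill a non-Abelian fundamental group. The computation is reminiscent of Sidki's weak commutativity~\cite{Sid}.

\begin{lemm}
\label{L:Triple}
Assume that $H$ is a non-Abelian simple group, that $\alpha$ is a homomorphism from~$H$ to a group~$Q$, and that some element~$c$ of~$Q$ satisfies $(\alpha(h)c)^3 = c^3$ for every~$h$ in~$H$. Then $\alpha$ is trivial.
\end{lemm}

\begin{proof}
Write $h_i$ for $c^{i-1}\alpha(h)c^{1-i}$. The maps $h \mapsto h_i$ are homomorphisms, and the hypothesis reads $h_1h_2h_3 = 1$. Applying it to~$gh$ and to~$g$, we obtain
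$$g_1h_1g_2h_2 = h_3\inv g_3\inv = h_3\inv g_1g_2,$$
that is,
\begin{equation}
\label{E:Triple}
g_2h_2g_2\inv = h_1\inv \cdot g_1\inv h_3\inv g_1.
\end{equation}
Replacing $h$ with~$h\inv$ and taking inverses gives $g_2h_2g_2\inv = g_1\inv h_3\inv g_1 \cdot h_1\inv$. So $h_1$ commutes with $g_1\inv h_3 g_1$, which means that $h_3$ commutes with~$(ghg\inv)_1$. For $h \neq 1$, the conjugates of~$h$ generate~$H$. Hence $h_3$ commutes with~$g_1$ for all $g, h$. Then \eqref{E:Triple} becomes $g_2h_2g_2\inv = h_1\inv h_3\inv = h_2$. Thus $c\,\alpha(H)c\inv$ is Abelian, and therefore trivial.
\end{proof}

\subsection{The example}
\label{SS:Example}

Let $H$ be the alternating group of degree~$5$. Start from the graph with vertices $u$, $v$, and~$w_h$ for $h$ in~$H$, where each~$w_h$ is joined to $u$ and to~$v$. Let $\gamma_h$ be the path $(u,w_h,v)$. For all $g,h \neq 1$, attach a disc along the loop $\gamma_g \gamma_1\inv \gamma_h \gamma_{gh}\inv$. The fundamental group at~$u$ of the resulting complex~$L$ is~$H$, the element~$h$ being represented by~$\gamma_h\gamma_1\inv$.

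We triangulate each disc as follows. Let $a_i$, $i \in \ZZ/8$, be the successive vertices of its boundary. Add new vertices~$b_i$ and~$o$, and the triangles
$$\{a_i,a_{i+1},b_i\}, \qquad \{a_{i+1},b_i,b_{i+1}\}, \qquad \{b_i,b_{i+1},o\}.$$
The initial graph is bipartite, and we always have $a_i \neq a_{i+2}$. So the neighbours of each new vertex span a cycle with no chord, of length $5$ or~$8$, and $L$ is a flag complex.

Let $A$ be the Artin--Tits group on the vertices of~$L$ in which the edges of~$L$ have label~$2$, the pair $\{u,v\}$ has label~$6$, and all other labels are infinite. It is even and of type~FC. Put $\chi(v) = -1$ and $\chi(s) = 1$ for $s \neq v$. There is no dead vertex, the only dead edge is~$\{u,v\}$, and we have $L_\emptyset = L$.

Let $A_L$ be the right-angled group associated with~$L$, and let $G$ be the kernel of the character of~$A_L$ given by the same values. Put $\bar v = v\inv$ and $\bar s = s$ for $s \neq v$. The elements~$\bar s$ form a system of standard generators of~$A_L$, all of height~$1$. For an edge path $\gamma = (f_1, \dots, f_l)$, write $\gamma^{[n]}$ for the word $f_1^n \cdots f_l^n$. By the theorem of Dicks and Leary~\cite{DiL}, $G$ is presented by the directed edges~$[s,t]$ of~$L$, which represent the elements~$\bar s\, \bar t\inv$, subject to the relations $\gamma^{[n]} = 1$ for all closed paths~$\gamma$ and all integers~$n$.

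The group~$A$ is the quotient of~$A_L$ by the normal closure of $r = (uv)^3(vu)^{-3}$. Now $A_L$ is the semidirect product of $G$ and~$\langle w_1 \rangle$, and $w_1$ commutes with~$r$. Hence
\begin{equation}
\label{E:Kernel}
\ker\chi = G/\langle\!\langle r \rangle\!\rangle,
\end{equation}
where the normal closure is taken in~$G$. Put $U_h = [u,w_h]$ and $V_h = [w_h,v]$. In~$G$, we have $U_hV_h = uv$ and $V_hU_h = vu$.

\begin{proof}[Proof of Proposition~\ref{P:Counter}]
Let $Q$ be the group generated by the directed edges of~$L$, subject to the following finitely many relations:

(a) $[s,t][t,s] = 1$ for each edge, and $\gamma^{[1]} = \gamma^{[-1]} = 1$ for the boundary~$\gamma$ of each triangle;

(b) $U_hV_h = U_1V_1$ for each~$h$ in~$H$;

(c) $(U_hV_h)^3 = (V_hU_h)^3$ for each~$h$ in~$H$.

\noindent These relations hold in~$\ker\chi$. By~\eqref{E:Kernel}, they present $\ker\chi$ provided that $\gamma^{[n]} = 1$ holds in~$Q$ for every closed path~$\gamma$ and every~$n$.

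By~(a), the three edges of a triangle commute in~$Q$, so its boundary~$\gamma$ satisfies $\gamma^{[n]} = 1$ for all~$n$. Hence, as in~\cite{Lea}, the map $\gamma \mapsto \gamma^{[n]}$ induces a homomorphism~$\alpha_n$ from $H = \pi_1(L,u)$ to~$Q$. For any closed path~$\gamma$, the element~$\gamma^{[n]}$ is conjugate to a value of~$\alpha_n$. So we must show that every~$\alpha_n$ is trivial. Put $y_n(h) = U_h^nV_h^n$, so that we have $y_n(h) = \alpha_n(h)\, y_n(1)$.

By~(b), the element $z = (U_hV_h)^3$ does not depend on~$h$, and, by~(c), it commutes with~$U_h$. As $y_{n+1}(h)\,y_n(h)\inv$ is $U_h^n\,(U_hV_h)\,U_h^{-n}$, its cube is~$z$. Taking inverses as well, we obtain, for all $n$ and~$h$,
\begin{equation}
\label{E:Cube}
\big(y_{n \pm 1}(h)\, y_n(h)\inv\big)^3 = z^{\pm 1}.
\end{equation}
Assume that $\alpha_n$ is trivial, so that $y_n(h) = y_n(1)$ holds for all~$h$. Let $n'$ be $n+1$ or~$n-1$, and put $c = y_{n'}(1)\,y_n(1)\inv$. By~\eqref{E:Cube}, the element $(\alpha_{n'}(h)c)^3$ does not depend on~$h$, so it equals~$c^3$. By Lemma~\ref{L:Triple}, $\alpha_{n'}$ is trivial. As $\alpha_0$ is trivial, so is every~$\alpha_n$.

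Thus $\ker\chi$ is isomorphic to~$Q$, and it is finitely presented. By~\cite{Ren}, this implies $\chi \in \Sigma^2(A)$.
\end{proof}

As $H$ is perfect and the link of~$\{u,v\}$ is nonempty, $\chi$ does satisfy the homological $2$-link condition, in agreement with Proposition~\ref{P:Main}.

\subsection{Further remarks}
\label{SS:Further}

For regular characters of groups with the $K(\pi,1)$ property, the homological case we have not settled is that of a dead edge of label~$6$, outside type~FC and the even type, with coefficients that are not of characteristic~$2$. There, Proposition~\ref{P:Main}(iv) still shows that, for $\chi$ in~$\Sigma^n(A;\ZZ)$, all the integral homology groups involved in the $n$-link condition are finite of odd order. By Proposition~\ref{P:Reduction}, a positive answer to the following question would close the gap.

\begin{ques}
Does $(A,E)$ satisfy Property~$\PN$ over every field whenever all labels in~$E$ are even and at least~$6$?
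\end{ques}

The bound~$6$ cannot be lowered. Assume that $E$ contains three edges $\{u,v\}$, $\{u,v'\}$, $\{u',v\}$ of label~$4$ and an edge $\{u',v'\}$ of label~$6$. Modulo the left ideal~$J$, we have $v' \equiv -u\inv \equiv v \equiv -u'{}\inv$, whence $u'v' \equiv -1$ and $p_{u'v'} \equiv 1$. So Property~$\PN$ fails, and our method says nothing about such edges.

Finally, Lemma~\ref{L:Triple} depends on the exponent being small. We do not know whether the homotopical link condition is necessary when all dead edges have sufficiently large labels.

%%%%

\end{document}
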